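# Asymptotic freeness down to the microscopic scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local law for every self-adjoint polynomial in independent Haar unitary matrices and arbitrary deterministic matrices. At distance $\eta$ from the real axis, the Stieltjes transform has sub-Gaussian fluctuations of size $O(1/(n\eta))$, and it agrees with the prediction of free probability up to one further logarithm. There is no stability or regularity hypothesis, and no energy is excluded. We deduce eigenvalue rigidity with error $O(\log^2 n)$. For every non-Hermitian polynomial in Haar unitary, GUE and Ginibre matrices, we prove that the Brown measure describes the eigenvalues down to the optimal scale $n^{-1/2}$, up to logarithms.

## 1. Introduction

Armstrong, Mingo, Speicher and Wilson [AMSW] devised their non-commutative cycle lemma to understand the fluctuations of $\sum_i(U_i+U_i^*)$ around Kesten's law. The underlying phenomenon, formalized by second-order freeness [MŚS], is that the *unnormalized* trace of a fixed polynomial in Haar unitaries differs from its free prediction by a quantity of order one. We show that this accuracy persists, up to logarithms, on every spectral scale and for every polynomial.

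### 1.1 Results

Let $U=(U_1,\dots,U_r)$ be independent Haar unitaries of dimension $n\ge2$. A *polynomial of size $s$* is an expression

$$P=\sum_j a_{j,0}\,y_{j,1}\,a_{j,1}\cdots y_{j,l_j}\,a_{j,l_j}. \tag{1.1}$$

Each letter $y$ is one of the $I_d\otimes U_i^{\pm1}$, and the coefficients $a\in M_d\otimes M_n$ are arbitrary deterministic matrices. The numbers $d$, $r$, $l_j$ and the number of terms are at most $s$. We call $P$ self-adjoint if it equals its formal adjoint.

Let $u_1,\dots,u_r$ be free Haar unitaries, free from $M_n$, in a tracial von Neumann algebra $(\mathcal M,\tau)$. The *free model* of $P(U)$ is $P(u)\in M_d\otimes\mathcal M$. We write $\operatorname{Tr}$ both for the matrix trace and for its extension $n\operatorname{Tr}_d\otimes\tau$. For self-adjoint $h$, put $\mathcal N_h(x)=\operatorname{Tr}1_{(-\infty,x]}(h)$.

**Theorem A (local law).** *Let $P$ be self-adjoint of size $s$, and put $H=P(U)$, $h=P(u)$. Let $B\in M_d\otimes M_n$ satisfy $\|B\|\le1$, let $\eta=\operatorname{Im}z>0$, and put*
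$$X=\eta\operatorname{Tr}B(H-z)^{-1}.$$
*There is a constant $C$, depending only on $s$, with the following properties.*

*(a) $\mathbb P(|X-\mathbb EX|>t)\le Ce^{-t^2/C}$ for all $t>0$.*

*(b) If $K\ge2$ bounds $|z|$, $1/\eta$ and the norms of the coefficients, then*
$$\big|\mathbb EX-\eta\operatorname{Tr}B(h-z)^{-1}\big|\le C\log(nK).$$

**Theorem B (rigidity).** *Let $D\ge1$, and suppose in addition that the coefficients have norm at most $n^D$. There is $C=C(s,D)$ such that, with probability at least $1-n^{-D}$, for all real $x$,*
$$\mathcal N_h(x-n^{-D})-C\log^2n\ \le\ \mathcal N_H(x)\ \le\ \mathcal N_h(x+n^{-D})+C\log^2n. \tag{1.2}$$
*The same holds with $\mathbb E\mathcal N_H$ in place of $\mathcal N_h$ and $\log n$ in place of $\log^2n$.*

A *fixed polynomial* has coefficients in $M_d$ that do not depend on $n$. Its letters are independent Haar unitaries, their inverses, and independent GUE matrices with entry variance $1/n$. This includes complex Ginibre matrices and their adjoints. We write $P_n$ for the random matrix and $p$ for the same polynomial in free Haar unitary and semicircular variables.

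For self-adjoint fixed polynomials and large $n$, (1.2) holds for $P_n$ and $p$ (Section 6). Hence the Kolmogorov distance to the limit law is $O(n^{-1}\log^2n)$ whenever the limiting distribution function is Hölder continuous. By [BM], this covers every nonconstant self-adjoint scalar polynomial in GUE matrices.

For general $p$, let $\mu_p$ be its Brown measure, the probability measure characterized by
$$\operatorname{Tr}\log|p-z|=dn\int\log|w-z|\,d\mu_p(w).$$
Put $\omega=1$ if no GUE letter occurs, and $\omega=\log n$ otherwise.

**Theorem C (local Brown law).** *For every fixed polynomial there is a finite set $\mathcal F\subset\mathbb C$ with the following property. For all $R,D\ge1$ there is $C$ such that, for $n\ge C$, each statement below holds with probability at least $1-n^{-D}$.*

*(a) For any given $z$ with $|z|\le R$ and $\operatorname{dist}(z,\mathcal F)\ge n^{-D}$,*
$$\big|\log|\det(P_n-z)|-\operatorname{Tr}\log|p-z|\big|\le C\omega\log n .$$

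*(b) Simultaneously for all $f\in C_c^2(\{|z|<R\})$, the eigenvalues $\lambda_j$ of $P_n$ satisfy*
$$\Big|\sum_jf(\lambda_j)-dn\int f\,d\mu_p\Big|\le C\omega\log n\,\|\Delta f\|_{L^1}+n^{-D}\|\Delta f\|_\infty .$$

*(c) The Wasserstein-1 distance between the empirical eigenvalue distribution and $\mu_p$ is at most $C\sqrt{\omega\log n/n}$.*

Part (b) has no exceptional points. The norm $\|\Delta f\|_{L^1}$ is invariant under dilation. So, where $\mu_p$ has a density bounded below, (b) is effective on every scale much larger than $\sqrt{\omega\log n/n}$.

The order in Theorem A(a) is attained by a single GUE matrix in the bulk. For that matrix the discrepancy in (1.2) is of order $\log n$ [CFLW], so at most one logarithm can be removed there. I do not know whether it can. The rate in Theorem C(c) is optimal up to logarithms, since $n$ points cannot approximate the circular law to better than order $n^{-1/2}$. The proofs use unitary invariance and do not cover general Wigner matrices.

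### 1.2 Previous results

For general polynomials, the estimates of Haagerup and Thorbjørnsen [HT] and of Parraud [P] need no stability assumption. They lose higher powers of $1/\eta$, however, and do not reach the scale $1/n$. Banna and Mai [BM] obtained Kolmogorov rates $n^{-c}$ for GUE polynomials, with a small $c$ depending on the degree.

Optimal-scale results, with losses $n^\varepsilon$, were known for special models or under stability conditions:

- Bao, Erdős and Schnelli treated $A+UBU^*$ in the regular bulk and at regular edges [BES1, BES2].
- Erdős, Krüger and Nemish [EKN] treated polynomials in Wigner matrices under conditions on the Dyson equation.
- Guionnet, Huang and Wang [GHW] verified stability at all but finitely many bulk energies, and proved bulk universality for noncomposite polynomials.

For non-Hermitian polynomials, convergence to the Brown measure was proved by Cook, Guionnet and Husson [CGH] for quadratic Ginibre polynomials, and by Han [H1] in any degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ] proved it for all GUE polynomials, and Han [H2] for Wigner polynomials with bounded entry densities. Basak and Dembo [BD] treated sums of Haar unitaries. These are macroscopic statements. Optimal-scale laws were known for particular models, such as the circular and single ring laws [BYY, BES3].

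To my knowledge, Theorems A and B are the first optimal-scale results for general polynomials in Haar unitary and deterministic matrices. Their uniformity is new even for $A+UBU^*$. Theorem C is, to my knowledge, the first local law for general non-Hermitian polynomials.

### 1.3 Method

There are two main observations.

1. Weighting Haar measure by an inverse determinant perturbs the matrices by *bounded rank*. This gives the fluctuation bounds (Section 3).
2. Up to a polynomial factor, the expected inverse determinant is the value of a finite-dimensional variational problem. This value is exactly multiplicative when every coefficient $a$ is replaced by $a\otimes I_m$. Qualitative asymptotic freeness as $m\to\infty$ therefore identifies it, and no self-consistent equation has to be inverted (Section 4).

The classical ingredients are linearization [HT], Herbst's argument, Cramér's tilting, Girko's Hermitization, and the reduction of Gaussian integrals for inverse determinants to Gram matrices (see [F]). Finite-rank decompositions of Haar measure are also used in [BES1]. The use of the coefficient algebra and its trace form in Section 7 is related to Han's method [H1, H2].

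## 2. Preliminaries

In Sections 2–5, constants depend only on $s$ unless stated otherwise.

**Rank.** Put $\rho(U,U')=\sum_i\operatorname{rank}(U_i-U_i')$. A measurable function $F$ is *$a$-Lipschitz* if $|F(U)-F(U')|\le a\rho(U,U')$. Telescoping gives $\operatorname{rank}(P(U)-P(U'))\le C\rho(U,U')$. By interlacing, Hermitian matrices satisfy

$$|\operatorname{Tr}g(H)-\operatorname{Tr}g(H')|\le\operatorname{rank}(H-H')\operatorname{var}(g), \tag{2.1}$$

where $\operatorname{var}(g)$ is the total variation on an interval containing both spectra. The same holds for singular values.

**Lemma 1 (linearization).** *Suppose the coefficients of $P$ have norm at most $K\ge2$. There are $k\le C$ and deterministic matrices $A,A'$ such that, with $\mathbf U=\bigoplus_{i=1}^rI_k\otimes U_i$,*
$$L:=A+A'\mathbf U=\mathcal E_1\,(P\oplus I)\,\mathcal E_2. \tag{2.2}$$
*Here $\mathcal E_j^{\pm1}$ are polynomials that do not involve the constant term of $P$, and $|\det\mathcal E_j|=1$. The norms of $A$, $A'$ and $\mathcal E_j^{\pm1}$ are at most $K^C$.*

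*Proof.* Let $\mathbf Y$ be the block-diagonal matrix listing all occurrences of letters in (1.1). Then $P=a+b\mathbf Y(I-\Theta\mathbf Y)^{-1}c$. Here $a$ is the constant term, $b$ and $c$ hold the first and last coefficients of the monomials, and $\Theta$ carries the inner coefficients on its superdiagonal. With the unipotent matrix $W=I-\Theta\mathbf Y$,

$$\begin{pmatrix}a&b\mathbf Y\\-c&W\end{pmatrix}=\begin{pmatrix}I&b\mathbf YW^{-1}\\0&I\end{pmatrix}\begin{pmatrix}P&0\\0&I\end{pmatrix}\begin{pmatrix}I&0\\-c&W\end{pmatrix}.$$

Each block column on the left has the form $\alpha+\beta y$ for one letter $y$. If $y=U_i^{-1}$, multiply that column on the right by $U_i$. Finally, add identity blocks and permute the columns. ∎

The identity is algebraic. It remains valid for free variables and, for fixed polynomials, with some $U_i$ replaced by Hermitian letters. We may always increase $k$. We put $q=kr$, and regard a vector in $\mathbb C^{qn}$ as a tuple $v=(v_i)$ of $n\times k$ matrices, so that $\mathbf Uv=(U_iv_i)$.

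## 3. Inverse determinants and bounded-rank perturbations

We use the following coupling. Let $v,w\in\mathbb C^{n\times k}$ satisfy $v^*v=w^*w$, and let $U^0$ be Haar. As a measurable function of $(U^0v,w)$, choose a unitary $W$ such that $WU^0v=w$ and $W$ is the identity on the orthogonal complement of the columns of $U^0v$ and $w$. Then

$$\operatorname{rank}(WU^0-U^0)\le2k,\qquad WU^0\text{ is uniform on }\{U:Uv=w\}. \tag{3.1}$$

Indeed, this set is a coset of the stabilizer of $v$, and the law of $WU^0$ is invariant under right multiplication by that stabilizer.

Let $Jv=(v,\mathbf Uv)$. A *quadratic determinant* is a function $\mathcal D(U)=\det(J^*QJ)$, where $Q\ge0$ is deterministic and $J^*QJ>0$ for every $U$. Since $J^*J=2I$, the functions $1$ and $\det(I+J^*QJ)$ are examples. By Lemma 1, so is $|\det P(U)|^2$ when $P(U)$ is always invertible.

**Lemma 2.** *Let $\mathcal D$ be a quadratic determinant, and put $Z=\mathbb E\mathcal D^{-1}$. For every real $a$-Lipschitz $F$,*
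$$\big|\log\mathbb E[e^F/\mathcal D]-\log Z-\log\mathbb Ee^F\big|\le2qa.$$

*Proof.* Draw $(v,U)$ from the probability measure
$$Z^{-1}\pi^{-qn}e^{-\langle Jv,QJv\rangle}\,dv\,dU.$$
Integrating out $v$ shows that $U$ has density $1/(Z\mathcal D)$ with respect to Haar measure.

The weight depends only on $v$ and $w=\mathbf Uv$. Hence, given $(v,w)$, the $U_i$ are independent and uniform subject to $U_iv_i=w_i$. Apply (3.1) with a Haar tuple $U^0$ independent of $(v,w)$. This couples the weighted law with Haar measure so that $\rho(U,U^0)\le2q$. Thus $|F(U)-F(U^0)|\le2qa$, which gives the claim. ∎

Write $\mathbb E^FX=\mathbb E[e^FX]/\mathbb Ee^F$.

**Lemma 3.** *Let $\mathcal D_1,\mathcal D_2$ be quadratic determinants, and put $Z_j=\mathbb E\mathcal D_j^{-1}$. If $X=\log(\mathcal D_1/\mathcal D_2)$ is $b$-Lipschitz and $F$ is real and $a$-Lipschitz, then*
$$\big|\mathbb E^FX-\log(Z_2/Z_1)\big|\le2q(2a+b).$$
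*In particular, $|\mathbb E^FX-\mathbb EX|\le4q(a+b)$.*

*Proof.* Apply Lemma 2 to both sides of the identity $e^{F+X}/\mathcal D_1=e^F/\mathcal D_2$. Together with Jensen's inequality, this gives
$$\mathbb E^FX\le\log\mathbb E^Fe^X\le\log(Z_2/Z_1)+2q(2a+b).$$
Exchanging the indices gives the lower bound. For the last assertion, compare with $F=0$. ∎

We pass to concentration through Herbst's identity, valid for bounded real $Y$:

$$\log\mathbb Ee^{t(Y-\mathbb EY)}=\int_0^t(\mathbb E^{\theta Y}Y-\mathbb EY)\,d\theta. \tag{3.2}$$

## 4. Comparison with the free model

Let $P^{(m)}$ be obtained from $P$ by replacing every coefficient $a$ by $a\otimes I_m$. It is evaluated at unitaries of dimension $mn$. For $K\ge2$, call $P$ *$K$-regular* if its coefficients have norm at most $K$ and $\|P^{(m)}(U)^{-1}\|\le K$ for all $m$ and $U$.

**Proposition 4.** *If $P$ is $K$-regular, then*
$$\big|\mathbb E\log|\det P(U)|-\operatorname{Tr}\log|P(u)|\big|\le C\log(nK).$$
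*With probability at least $1-n^{-D}$, the same bound holds without the expectation, with $C=C(s,D)$.*

The proof uses three lemmas. The first is a local limit lower bound with no nondegeneracy assumption.

**Lemma 5.** *Let $g$ be a standard complex Gaussian vector in $\mathbb C^N$. Let $M_1,\dots,M_\nu$ be Hermitian contractions, and put $X_a=g^*M_ag-\operatorname{Tr}M_a$. Then*
$$\mathbb P(|X|_\infty\le C_\nu)\ge N^{-\nu/2}/C_\nu,$$
*where $C_\nu$ depends only on $\nu$.*

*Proof.* Put $\delta=(2^{\nu+4}\nu)^{-1}$. For $|\theta|_\infty\le\delta$, let $\mu_j$ be the eigenvalues of $\sum\theta_aM_a$. Put $\xi(\theta)=\sum\mu_j^2$, which is a quadratic form in $\theta$. The characteristic function of $X$ is

$$\varphi(\theta)=\prod_j\frac{e^{-i\mu_j}}{1-i\mu_j}=e^{-\xi/2+\gamma},\qquad|\gamma|\le\sum_j|\mu_j|^3\le\nu\delta\xi.$$

Therefore
$$|\varphi-e^{-\xi/2}|\le\nu\delta\,\xi e^{-\xi/4}\le8\nu\delta\, e^{-\xi/8}.$$

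Let $w(\theta)=\prod_a(1-|\theta_a|/\delta)_+$ and $I=\int we^{-\xi/2}$. Since $w(2\theta)\le w(\theta)$, rescaling gives $\int we^{-\xi/8}\le2^\nu I$. Hence $\int w|\varphi-e^{-\xi/2}|\le I/2$. Fourier transformation now yields

$$\mathbb E\hat w(X)\ge I/2,\qquad \mathbb E\hat w(X-y)\le3I/2\quad(y\in\mathbb R^\nu).$$

The Fejér kernel $\hat w$ is nonnegative and is bounded below on the unit cube centred at $0$. The second inequality therefore shows that $X$ lies in any given unit cube with probability at most $C_\nu I$.

Also $\hat w(x)\le C_\nu\prod_a(1+x_a^2)^{-1}$. Summing over cubes gives $\mathbb E[\hat w(X);|X|_\infty>R]\le I/4$ for some $R=R(\nu)$. Thus $\mathbb P(|X|_\infty\le R)\ge I/C_\nu$. Finally, $\xi\le\nu^2N|\theta|_\infty^2$ gives $I\ge N^{-\nu/2}/C_\nu$. ∎

Write $x\in\mathbb C^{2qn}$ as a tuple of $2r$ matrices $x_j\in\mathbb C^{n\times k}$. Let $\mathcal B$ be the space of Hermitian block-diagonal matrices with $2r$ blocks of dimension $k$, and put $\Gamma(x)=\bigoplus_jx_j^*x_j\in\mathcal B$.

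For $\Lambda\in\mathcal B$, define $\hat\Lambda x=(x_j\Lambda_j)_j$. Then $\langle x,\hat\Lambda x\rangle=\operatorname{Tr}\Lambda\Gamma(x)$, and $\hat\Lambda$ has the eigenvalues of $\Lambda$, each repeated $n$ times. For $Q\ge0$ and positive definite $T\in\mathcal B$, put

$$V(T)=\pi^{-2qn}\int_{\Gamma(x)\le T}e^{-\langle x,Qx\rangle}dx,\qquad\chi(T)=\inf_{\Lambda\in\mathcal B,\ \Lambda>0}\frac{e^{\operatorname{Tr}\Lambda T}}{\det(Q+\hat\Lambda)}.$$

**Lemma 6.** *Uniformly in $Q$ and $T$, we have $n^{-C}\chi(T)\le V(T)\le\chi(T)$.*

*Proof.* Let $\mathbb E_\Lambda$ refer to the centred complex Gaussian with covariance $\Sigma=(Q+\hat\Lambda)^{-1}$. Then

$$V(T)=\det(Q+\hat\Lambda)^{-1}\,\mathbb E_\Lambda\big[e^{\operatorname{Tr}\Lambda\Gamma};\ \Gamma\le T\big]. \tag{4.1}$$

This gives the upper bound.

Write $x=\Sigma^{1/2}g$, and note that $\Sigma^{1/2}\hat\Lambda\Sigma^{1/2}\le I$. It follows that the coordinates of $\Lambda^{1/2}\Gamma\Lambda^{1/2}$ in a Hilbert–Schmidt orthonormal basis of $\mathcal B$ are quadratic forms in $g$ of norm at most one. By Lemma 5, there is a constant $b>0$, independent of $Q$ and $\Lambda$, such that

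$$-b\Lambda^{-1}\le\Gamma-\mathbb E_\Lambda\Gamma\le b\Lambda^{-1} \tag{4.2}$$

with probability at least $n^{-C}$.

Choose $\Lambda>0$ to minimize
$$\operatorname{Tr}\Lambda T-\log\det(Q+\hat\Lambda)-b\log\det\Lambda.$$
A minimizer exists, because this function tends to $+\infty$ at infinity and at the boundary of the cone. The critical point equation is $T=\mathbb E_\Lambda\Gamma+b\Lambda^{-1}$.

On the event (4.2), we therefore have $T-2b\Lambda^{-1}\le\Gamma\le T$. In particular $\operatorname{Tr}\Lambda\Gamma\ge\operatorname{Tr}\Lambda T-4qb$. Substituting in (4.1) proves the lower bound. ∎

For $S=\bigoplus_{i=1}^rS_i>0$, with blocks of dimension $k$, define

$$f(S)=(n/e)^{qn}(\det S)^{-n}e^{-\operatorname{Tr}S}\chi(S\oplus S),\qquad f_*=\sup_Sf(S).$$

If $(n,Q)$ is replaced by $(mn,Q\otimes I_m)$, the new functions satisfy $\chi^{(m)}(mT)=\chi(T)^m$ and $f^{(m)}(mS)=f(S)^m$. Hence

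$$f_*^{(m)}=f_*^m. \tag{4.3}$$

**Lemma 7.** *If $0\le Q\le\kappa I$ with $\kappa\ge2$, then*
$$\big|\mathbb E\log\det(I+J^*QJ)+\log f_*\big|\le C\log(n\kappa).$$

*Proof.* **Step 1: add $k$ dimensions.** Extend $Q$ by zero to dimension $n+k$. Let $\tilde{\mathcal D}(\tilde U)$ be the corresponding determinant on $U(n+k)^r$, and put $\tilde Z=\mathbb E\tilde{\mathcal D}^{-1}$.

By (2.1), $\log\tilde{\mathcal D}$ is $C\log\kappa$-Lipschitz. At $\tilde U=U\oplus I_k$ it equals $\log\det(I+J^*QJ)$. Apply (3.1) with $v=w$ consisting of the last $k$ basis vectors, and then Lemma 3 with $\mathcal D_2=1$ and $F=0$. We obtain

$$\mathbb E\log\det(I+J^*QJ)=-\log\tilde Z+O(\log\kappa).$$

**Step 2: pass to Gram matrices.** Let $\tilde v_i$ be independent standard complex Gaussian $(n+k)\times k$ matrices. Let $v_i$ and $w_i$ be the first $n$ rows of $\tilde v_i$ and $\tilde U_i\tilde v_i$. Then $\tilde Z=\mathbb Ee^{-\langle x,Qx\rangle}$ with $x=(v,w)$. Put $S_i=\tilde v_i^*\tilde v_i$, and recall the integral over positive $k\times k$ matrices

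$$\gamma_l=\int_{S>0}(\det S)^le^{-\operatorname{Tr}S}dS=\pi^{k(k-1)/2}\prod_{j=0}^{k-1}(l+j)!.$$

The Wishart matrix $S_i$ has density $\gamma_n^{-1}(\det S_i)^ne^{-\operatorname{Tr}S_i}$. The Gram matrix of the last $k$ rows has density $\gamma_0^{-1}e^{-\operatorname{Tr}(\cdot)}$. Consequently, given $S_i$, the density of $v_i$ is

$$\pi^{-kn}(\gamma_n/\gamma_0)(\det S_i)^{-n}\,1\{v_i^*v_i\le S_i\}.$$

Given $S_i$, the matrices $v_i$ and $w_i$ are independent and identically distributed. Thus

$$\tilde Z=(\gamma_n/\gamma_0^2)^r\int(\det S)^{-n}e^{-\operatorname{Tr}S}V(S\oplus S)\,dS.$$

Lemma 6 and Stirling's formula give $\log\tilde Z=\log\int f\,dS+O(\log n)$.

**Step 3: compare the integral with the supremum.** Choosing $\Lambda=n(S\oplus S)^{-1}$ gives

$$f(S)\le e^{qn}\det(S/n)^ne^{-\operatorname{Tr}S}\le2^{qn}e^{-\operatorname{Tr}S/2}. \tag{4.4}$$

At $S=(n/\kappa)I$, the inequality $e^{\lambda/\kappa}/(\kappa+\lambda)\ge1/\kappa$ gives $\chi(S\oplus S)\ge\kappa^{-2qn}$. Hence $f_*\ge(e^2\kappa)^{-qn}$.

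For large $C_1$, the region $\operatorname{Tr}S>C_1n\kappa$ therefore contributes at most $f_*$ to the integral, and $f<f_*/2$ there. Its complement has volume at most $(n\kappa)^C$. So $\int f\le(n\kappa)^Cf_*$.

Conversely, choose $S_0$ with $f(S_0)\ge f_*/2$. Then $\operatorname{Tr}S_0\le C_1n\kappa$, and (4.4) gives $\det S_0\ge\kappa^{-C}$. Since $\chi$ is increasing, $f\ge f_*/C$ on the set
$$S_0\le S\le\big(1+(n\kappa)^{-1}\big)S_0.$$
Its volume is a constant times $(n\kappa)^{-rk^2}(\det S_0)^k$. Hence $\int f\ge(n\kappa)^{-C}f_*$. ∎

*Proof of Proposition 4.* Take $L$ from Lemma 1. All its amplifications satisfy $\|(L^{(m)})^{-1}\|\le K^C$. Choose $\beta=(nK)^{C'}$ so large that, for every $m$,

$$0\le\log\det(I+\beta L^{(m)*}L^{(m)})-mqn\log\beta-2\log|\det P^{(m)}|\le m.$$

Apply Lemma 7 to $Q\otimes I_m$, where $Q=\beta\,(A\ \,A')^*(A\ \,A')$. By (4.3),

$$\frac2m\,\mathbb E\log|\det P^{(m)}|=-\log f_*-qn\log\beta+O\Big(1+\frac{\log(mnK)}m\Big).$$

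Now fix $n$ and let $m\to\infty$. The singular values of $P^{(m)}$ stay in a compact subset of $(0,\infty)$. Haar unitaries are asymptotically free from each other and from $M_n\otimes I_m$ (Voiculescu; see [MS, Chapter 4]). The left side therefore tends to $2\operatorname{Tr}\log|P(u)|$. Comparing with $m=1$ proves the first assertion.

By (2.1), $Y=\log|\det P|^2$ is $C\log(nK)$-Lipschitz. Lemma 3 and (3.2) give $\mathbb Ee^{\pm(Y-\mathbb EY)}\le(nK)^C$. Markov's inequality proves the second assertion. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem A.* For $|\zeta|\le1/2$, put $P_\zeta=P-z+\zeta\eta B$. All its amplifications have inverses of norm at most $2/\eta$. The matrix $P_\zeta(U)^{-1}-P_\zeta(U')^{-1}$ has norm at most $4/\eta$ and rank at most $C\rho(U,U')$. So $\eta\operatorname{Tr}BP_\zeta^{-1}$ is $C$-Lipschitz. In particular, so are $X$ and

$$X_\zeta:=\log|\det P_\zeta|-\log|\det P_0|=\operatorname{Re}\int_0^\zeta\eta\operatorname{Tr}BP_{\zeta'}^{-1}\,d\zeta'.$$

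Taking the first Fourier coefficient on the circle $|\zeta|=1/2$ gives

$$X=\frac2\pi\int_0^{2\pi}X_{\frac12e^{i\theta}}\,e^{-i\theta}d\theta. \tag{5.1}$$

Lemma 3 applies to $2X_\zeta$. Hence, for every real $a$-Lipschitz $F$,

$$|\mathbb E^FX-\mathbb EX|\le C(1+a). \tag{5.2}$$

For $Y=\operatorname{Re}X$ or $\operatorname{Im}X$, identity (3.2) now gives $\log\mathbb Ee^{t(Y-\mathbb EY)}\le C(1+t^2)$ for all real $t$. This proves (a).

By the basic properties of the Fuglede–Kadison determinant [FK], the free counterpart of $X_\zeta$ equals $\operatorname{Re}\operatorname{Tr}\log(1+\zeta\eta B(h-z)^{-1})$. So (5.1) also holds in the free model. Each $P_\zeta$ is $2K$-regular, and (b) follows from Proposition 4. ∎

*Proof of Theorem B.* Choose a deterministic $M=n^C$ exceeding $1+\|H\|$ and $1+\|h\|$. Put $\delta=n^{-D}/3$, $\eta_0=\delta/n$ and $\eta_1=Mn$. Define

$$g(y)=\frac12-\frac1\pi\int_{\eta_0}^{\eta_1}\operatorname{Re}\frac{d\eta}{y-i\eta}=\frac12-\frac1\pi\Big(\arctan\frac y{\eta_0}-\arctan\frac y{\eta_1}\Big).$$

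Then $0\le g\le1$ and $\operatorname{var}(g)\le2$. Moreover $|g(y)-1_{y<0}|\le C/n$ for $\delta\le|y|\le3M$. For $|x|\le2M$, the function $Y_x=\operatorname{Tr}g(H-x)$ is therefore $C$-Lipschitz and satisfies

$$\mathcal N_H(x-\delta)-C\le Y_x\le\mathcal N_H(x+\delta)+C. \tag{5.3}$$

The same inequalities hold in the free model and in expectation.

Integrate Theorem A(b) and (5.2), with $B=I$, against $d\eta/\eta$. This gives

$$|\mathbb EY_x-\operatorname{Tr}g(h-x)|\le C\log^2n,\qquad|\mathbb E^FY_x-\mathbb EY_x|\le C(1+a)\log n.$$

By (3.2), $\mathbb Ee^{\pm(Y_x-\mathbb EY_x)}\le n^C$. A union bound shows that, with probability at least $1-n^{-D}$, we have $|Y_x-\mathbb EY_x|\le C\log n$ for all $x\in\delta\mathbb Z\cap[-2M,2M]$. Both assertions follow from (5.3) and monotonicity. ∎

## 6. GUE letters

From now on $P$ is a fixed polynomial, and constants may depend on $P$, $R$ and $D$. "With high probability" means with probability at least $1-n^{-D'}$ for large $n$. Here $D'$ can be prescribed arbitrarily, and the constants may depend on it.

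We allow the GUE entries to have variance $t/n$, uniformly for $t\in[1/2,1]$, and write $p^t$ for the free limit. Write each GUE matrix as $V_i\Xi_iV_i^*$, with $\Xi_i$ diagonal and $V_i$ an independent Haar unitary. With high probability, $\|\Xi_i\|\le3$, and $\mathcal N_{\Xi_i}$ is uniformly within $C\log n$ of $n$ times the semicircle distribution function. The latter follows from the logarithmic rigidity of GUE eigenvalues [BMP, Corollary 1.5].

Condition on such $\Xi_i$. Then $P_n$ has the form (1.1). Denote its free model by $p'$.

**Lemma 8.** *If $P$ is self-adjoint, then $\sup_x|\mathcal N_{p'}(x)-\mathcal N_{p^t}(x)|\le C\log n$. The constant does not depend on the coefficients of $P$.*

*Proof.* Consider two nondecreasing sequences $\alpha,\beta$ of equal length whose counting functions differ by at most an integer $l$. We claim that they are the spectra of Hermitian matrices whose difference has rank at most $2l$.

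Put $\gamma_j=\max(\alpha_j,\beta_j)$, and extend $\alpha$ by $+\infty$. For $a=0,\dots,l$, the sequences $(\min(\gamma_j,\alpha_{j+a}))_j$ lead from $\alpha$ to $\gamma$, and consecutive sequences interlace. By the converse of the interlacing theorem, each step is a rank-one perturbation. Doing the same for $\beta$ proves the claim.

Thus $\Xi_i\otimes I_m$ is within rank $Cm\log n$ of a matrix whose eigenvalues are the $mn$ semicircle quantiles. Conjugate both matrices by the same Haar unitary, independently for each $i$, and evaluate $P$ on the two resulting tuples. The counting functions differ by at most $Cm\log n$. Divide by $m$ and let $m\to\infty$, using asymptotic freeness. ∎

Together with Theorem B, this proves (1.2) for fixed self-adjoint polynomials.

For general $P$, $|z|\le R$ and $0\le\varepsilon\le1$, put

$$\ell_n(\varepsilon)=\tfrac12\log\det(|P_n-z|^2+\varepsilon^2),\qquad\psi(\varepsilon)=\tfrac12(\operatorname{Tr}_d\otimes\tau)\log(|p^t-z|^2+\varepsilon^2).$$

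For $\varepsilon>0$, apply Proposition 4 to $(P-z)^*(P-z)+\varepsilon^2$, and also Lemma 8 if there are GUE letters. For each $z,t,\varepsilon$, with high probability and with uniform constants,

$$|\ell_n(\varepsilon)-n\psi(\varepsilon)|\le C\omega\log(n/\varepsilon). \tag{6.1}$$

## 7. Proof of Theorem C

We must remove the regularization in (6.1). We first show that only $O(\omega)$ singular values are very small. We then show that adding a bounded number of rows and columns contracts their contribution to the log-determinant.

### 7.1 A monic pencil and the exceptional set

Write each Haar unitary as $U_i=(I+\mathrm iY_i)(I-\mathrm iY_i)^{-1}$, with $Y_i$ Hermitian. For a GUE letter, let $Y_i$ be the matrix itself. Let $Y^{[j]}$ be the tuple of upper-left $j\times j$ corners.

We use Hua's theorem (see [BO]): in the unitary case, $Y_i^{[j]}$ has density proportional to $\det(I+Y^2)^{-j}$, and its Cayley transform is Haar in $U(j)$. So the matrix $P^{[j]}$ built from $Y^{[j]}$ is the model of Section 6 in dimension $j$, with $t=j/n$. With high probability, all $\|Y_i\|\le n^C$ and the GUE norms are at most $3$. The corners inherit these bounds.

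Apply Lemma 1 to $P-z$, and multiply the columns belonging to $U_i$ on the right by $I-\mathrm iY_i$. The result is affine in $Y$. Its constant term $L_0(z)\in M_q$ is singular only at the eigenvalues of the value of $P$ at $Y=0$. Multiplying on the left by $L_0(z)^{-1}$ gives

$$\mathcal L(Y)=I+\sum_iA_i(z)\otimes Y_i,\qquad A_i\in M_q(\mathbb C(z)).$$

Consider the $\mathbb C(z)$-span of all words of length at least two in the $A_i$. Choose a basis $(b_\alpha)$ consisting of such words, and let $m\ge2$ bound their lengths. The symmetric matrix $(\operatorname{Tr}b_\alpha b_\beta)$ has a nonsingular principal submatrix whose dimension is its rank. Let $\mathcal I$ be the index set of this submatrix, which may be empty.

Define $\mathcal F$ to consist of the zeros of $\det L_0$, the zeros of this principal minor, and the poles of the coefficients expressing $A_iA_j$ and $A_ib_\alpha$ in the basis.

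Fix $z$ as in Theorem C(a). The finitely many rational functions just mentioned, and the reciprocal of the minor, are bounded by $n^C$ at $z$. Put $\mathcal L_j=\mathcal L(Y^{[j]})$. It is almost surely invertible, since its determinant is a polynomial equal to $1$ at $Y=0$. On the norm event above,

$$\text{the ordered singular values of }\mathcal L_j\text{ and }(P^{[j]}-z)\oplus I\text{ agree up to factors }n^C. \tag{7.1}$$

**Lemma 9.** *Let $G=\mathcal L_j^{-1}$, with $q\times q$ blocks $G_{xx'}$ for $x,x'\le j$. Put $T_j=\max_{x,x',\alpha}|\operatorname{Tr}G_{xx'}b_\alpha|$, an empty maximum being $0$. On the norm event,*
$$\|G\|\le n^C(1+T_j)^q.$$

*Proof.* Let $\mathcal A\subset M_q$ be the algebra spanned by the words of length at least two, evaluated at $z$. It is spanned by the $b_\alpha(z)$. Put
$$\mathcal R=\{a\in\mathcal A:\operatorname{Tr}(ab)=0\text{ for all }b\in\mathcal A\}.$$
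By the choice of $\mathcal F$, it suffices to test this condition on the $b_\alpha$ with $\alpha\in\mathcal I$.

Cyclicity of the trace gives $A_i\mathcal R\subset\mathcal R$. Every $a\in\mathcal R$ has $\operatorname{Tr}a^l=0$ for $l\ge2$, and so is nilpotent. An algebra of nilpotent matrices is strictly triangularizable, so $\mathcal R^q=0$.

Put $M=\mathcal L_j-I$. Then $G=I-M+M^2G$, and the blocks of $M^2G$ lie in $\mathcal A$ by Cayley–Hamilton. Replace each block of $M^2G$ by the element of $\operatorname{span}\{b_\alpha:\alpha\in\mathcal I\}$ that has the same traces against these $b_\alpha$. This turns $G$ into a matrix $G'$ with $\|G'\|\le n^C(1+T_j)$, such that $G-G'$ has blocks in $\mathcal R$.

The matrix $W=I-\mathcal L_jG'=\mathcal L_j(G-G')$ also has blocks in $\mathcal R$. Thus $W^q=0$, and $G=G'(I+W+\dots+W^{q-1})$. ∎

### 7.2 Few singular values are small

**Lemma 10.** *There is $C_1\ge1$ such that $0\le\psi(\varepsilon)-\psi(0)\le1/n$ whenever $\varepsilon\le n^{-C_1}$, $t\in[1/2,1]$ and $z$ is as in Theorem C(a).*

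*Proof.* Put $\mu(\sigma)=(\operatorname{Tr}_d\otimes\tau)1_{[0,\sigma]}(|p^t-z|)$.

We first show that $\mu(0)=0$ for every $z\notin\mathcal F$ with $|z|\le R$. Fix a large $n$. For each $\varepsilon$, (6.1) gives, with probability at least $3/4$,
$$\ell_n(0)\le\ell_n(\varepsilon)\le n\mu(0)\log\varepsilon+Cn+C\omega\log(n/\varepsilon).$$
Since $\ell_n(0)>-\infty$ almost surely, letting $\varepsilon\to0$ forces $n\mu(0)\le C\omega$. Now let $n\to\infty$.

Let $L$ be the pencil (2.2) of $P-z$, evaluated at the free variables, and put
$$\phi(z,t,\varepsilon)=(\operatorname{Tr}_q\otimes\tau)\,\varepsilon^2(L^*L+\varepsilon^2)^{-1}.$$
We claim that $\phi$ is semialgebraic for $\varepsilon>0$.

The Hermitization $\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$ is a constant matrix plus a sum of self-adjoint elements $x_i$ that are free over $M_{2q}$, each involving a single letter. The Cauchy transform $G_{x_i}(b)=(\mathrm{id}\otimes\tau)(b-x_i)^{-1}$ is an integral over the unit circle of a rational function of bounded degree. For a semicircular letter, this follows by substituting $2\sqrt t\cos\theta$, with weight $2\sin^2\theta$. By the residue theorem, $G_{x_i}$ is semialgebraic in $(b,t)$ on $\operatorname{Im}b>0$.

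The subordination theorem of [BMS] states that, for self-adjoint $x,y$ free over $M_{2q}$, we have $G_{x+y}(b)=G_x(w)$. Here $w$ is the unique solution with $\operatorname{Im}w>0$ of
$$w=h_y(h_x(w)+b)+b,\qquad h_x(w)=G_x(w)^{-1}-w.$$
Induction and the Tarski–Seidenberg theorem prove the claim.

Let $\Omega_\theta$ be the compact set of $(z,t)$ with $|z|\le R$, $\operatorname{dist}(z,\mathcal F)\ge\theta$ and $t\in[1/2,1]$. On $\Omega_\theta$ the operator $L$ is injective, so $\phi$ decreases to $0$ as $\varepsilon\downarrow0$. By Dini's theorem the convergence is uniform. Hence
$$\theta\longmapsto\sup\{\varepsilon\le1:\ \phi(\cdot,\cdot,\varepsilon)\le\theta/2\text{ on }\Omega_\theta\}$$
is a positive semialgebraic function. Near $0$, such a function is bounded below by a power of $\theta$ [BCR, §2.6].

By (2.2), $\mu(\sigma)\le2\phi(z,t,C\sigma)$. So there is $C_0\ge1$ such that $\mu(\theta^{C_0})\le\theta$ on $\Omega_\theta$ for all small $\theta$. For our $z$, this gives $\mu(\sigma)\le\sigma^{1/C_0}$ whenever $\sigma\le n^{-DC_0}$. Therefore, for $\varepsilon\le n^{-2DC_0}$,

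$$\varepsilon\psi'(\varepsilon)=\int\frac{\varepsilon^2}{\sigma^2+\varepsilon^2}\,d\mu(\sigma)\le\mu(\sqrt\varepsilon)+C\varepsilon\le C\varepsilon^{1/(2C_0)}.$$

Integration proves the lemma. ∎

Apply (6.1) in each dimension $j\in[n/2,n]$, at $\varepsilon=n^{-C_1}$ and at $\varepsilon_1=n^{-2C_1}$. By Lemma 10, $\ell_j(\varepsilon)-\ell_j(\varepsilon_1)\le C\omega\log n$. Every singular value contributes nonnegatively to this difference, and each one below $\varepsilon_1$ contributes at least $C_1\log n-1$. Hence, with high probability,

$$P^{[j]}-z\text{ has at most }C\omega\text{ singular values below }\varepsilon_1\qquad(n/2\le j\le n). \tag{7.2}$$

### 7.3 Adding rows and columns

**Lemma 11.** *With high probability, $\log|\det\mathcal L_j|\ge-C\log n$ for $1\le j\le m$, and for $1\le j\le n-m$,*
$$\log|\det\mathcal L_{j+m}|\ge\log|\det\mathcal L_j|+q^{-1}\log^+\|\mathcal L_j^{-1}\|-C\log n.$$

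*Proof.* Condition on $Y^{[j]}$. Let $y\in\mathbb R^N$, with $N\le Cn$, list the real coordinates of the new entries of $Y^{[j+m]}$. They occupy $qm$ rows and $qm$ columns of the pencil. So $\Pi(y)=\det\mathcal L_{j+m}$ is a polynomial of degree at most $\nu=2qm$. Let $\|\Pi\|$ be its supremum on the complex unit polydisc. We claim that, with high probability,

$$|\Pi(y)|\ge n^{-C}\|\Pi\|. \tag{7.3}$$

With high probability, $y$ lies in a ball of polynomial radius. On any such ball, the logarithm of its conditional density has gradient at most $n^C$. This is clear in the Gaussian case. In the Cayley case it follows from $\|Y(I+Y^2)^{-1}\|\le1$.

Cover the ball by disjoint cubes $\mathcal C$ of side $n^{-C'}$, on each of which the density varies by a factor of at most $2$. Markov's inequality for derivatives of polynomials, followed by Taylor's formula, gives $\|\Pi\|\le n^C\sup_{\mathcal C}|\Pi|$. Here we use that the degree is bounded, so that Taylor's formula has at most $n^C$ terms.

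The Remez inequality of Brudnyi and Ganzburg [BG] states that, for measurable $E\subset\mathcal C$,
$$\sup_{\mathcal C}|\Pi|\le(4N|\mathcal C|/|E|)^\nu\sup_E|\Pi|.$$
So the event $|\Pi|\le\delta\sup_{\mathcal C}|\Pi|$ has conditional probability at most $8N\delta^{1/\nu}$ in each cube. Taking $\delta$ to be a large negative power of $n$ proves (7.3).

We now bound $\|\Pi\|$ from below. First, $\Pi(0)=\det\mathcal L_j$. Next, points of the polydisc allow the new matrix entries to be arbitrary complex numbers of modulus at most one, with no Hermitian constraint.

Given $b_\alpha=A_{i_1}\cdots A_{i_l}$ and $x,x'\le j$, consider the path
$$x\to j+1\to\cdots\to j+l-1\to x'.$$
Give $Y_{i_1}$ the entry $\zeta$ on the first edge, and give $Y_{i_a}$ the entry $1$ on the $a$-th edge for $a\ge2$. Set all other new entries to zero. The new diagonal block of the pencil is unipotent, so the Schur complement formula gives
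$$\Pi=\det\big(\mathcal L_j+(-1)^{l-1}\zeta\,b_\alpha\otimes e_{xx'}\big).$$
Cauchy's estimate for the derivative at $\zeta=0$ yields $|\det\mathcal L_j|\,|\operatorname{Tr}G_{x'x}b_\alpha|\le\|\Pi\|$. Thus $\|\Pi\|\ge|\det\mathcal L_j|\max(1,T_j)$.

Lemma 9, (7.3) and a union bound give the second assertion. For the first, apply the proof of (7.3) starting from the empty corner, where $\Pi(0)=1$. ∎

### 7.4 Conclusion

*Proof of Theorem C(a).* Work on the intersection of the high-probability events above. By (7.1) and (7.2), there is $\varepsilon_2=n^{-C}$ such that $\mathcal L_j$ has at most $C\omega$ singular values below $\varepsilon_2$ whenever $j\ge n/2$. Summing over the singular values $\sigma$ of $\mathcal L_j$, put

$$\delta_j=\sum_\sigma\log^+(\varepsilon_2/\sigma)=\sum_\sigma\log\max(\sigma,\varepsilon_2)-\log|\det\mathcal L_j|.$$

The matrices $\mathcal L_{j+m}$ and $\mathcal L_j\oplus I$ differ by bounded rank. By (2.1), the last sum changes by at most $C\log n$ from $j$ to $j+m$. Lemma 11 therefore gives $\delta_j\le C\log n$ for $j\le m$, and

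$$\delta_{j+m}\le\delta_j-q^{-1}\log^+\|\mathcal L_j^{-1}\|+C\log n.$$

In particular, $\delta_j\le Cn\log n$ for all $j$. For $j\ge n/2$ we also have $\delta_j\le C\omega\log^+\|\mathcal L_j^{-1}\|$, and hence

$$\delta_{j+m}\le\Big(1-\frac1{C\omega}\Big)\delta_j+C\log n.$$

Iterating over $j\equiv n\pmod m$, from $n/2$ to $n$, yields $\delta_n\le C\omega\log n$.

By (7.1) and (7.2), the singular values of $P_n-z$ below $\varepsilon_1$ now satisfy $\sum\log(1/\sigma)\le C\omega\log n$. With $\varepsilon=\varepsilon_1/n$, it follows that

$$0\le\ell_n(\varepsilon)-\ell_n(0)=\tfrac12\sum_\sigma\log(1+\varepsilon^2/\sigma^2)\le C\omega\log n.$$

Combining this with (6.1) and Lemma 10 gives $|\ell_n(0)-n\psi(0)|\le C\omega\log n$, which is (a). ∎

*Proof of Theorem C(b) and (c).* Put $e(z)=\log|\det(P_n-z)|-\operatorname{Tr}\log|p-z|$. Then

$$\sum_jf(\lambda_j)-dn\int f\,d\mu_p=\frac1{2\pi}\int e(z)\,\Delta f(z)\,d^2z.$$

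Apply (a) with exponent $3D+10$. The set $E=\{|z|\le R:|e(z)|>C\omega\log n\}$ has expected area at most $Cn^{-3D-10}$, including the neighbourhood of $\mathcal F$. So its area is at most $n^{-2D-4}$ with probability at least $1-Cn^{-D-6}$.

When $\|P_n\|\le C$, the function $e$ is the difference of the logarithmic potentials of two measures of mass $dn$ on a bounded set. Hence $\|e\|_{L^2(|z|\le R)}\le Cn$. Cauchy–Schwarz gives $\int_E|e|\le n^{-D}$, which proves (b).

For (c), let $f$ be $1$-Lipschitz on $\mathbb C$ with $f(0)=0$. Cut it off outside a fixed disc containing both supports, and mollify it at scale $\delta$. This changes the integrals by $O(\delta)$ and produces a Laplacian bounded by $C/\delta$. By (b), the Wasserstein distance is at most $C\delta+C\omega\log n/(n\delta)$. Take $\delta=\sqrt{\omega\log n/n}$. ∎
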